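\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{Que}{Question}
\numberwithin{equation}{section}

\newcommand{\hp}{h_{\mathrm{pol}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\operatorname{Im}}
\def\vep{\varepsilon}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\TT{\mathbb{T}}
\def\cA{\mathcal{A}}

\begin{document}

\title[Polynomial entropy of analytic maps]{Polynomial entropy of surface automorphisms and of analytic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the polynomial entropies of the automorphisms of compact K\"ahler surfaces are exactly $0$, $\infty$ and the rational numbers between $1$ and $3$. This answers a question of Cantat and Paris-Romaskevich, who asked whether a finite value other than $0$, $1$, $2$ can occur. For parabolic automorphisms we give a formula in terms of the singular fibers. We also construct real analytic diffeomorphisms of polynomial entropy at most $2$ whose action on homology grows with arbitrarily large degree. Thus Yomdin's inequality has no analogue at the polynomial scale.
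\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Polynomial entropy.}
Let $f$ be a homeomorphism of a compact metric space $(X,d)$. Two points $x,y$ are $(n,\vep)$-close if $d(f^tx,f^ty)<\vep$ for $0\le t<n$. The points $(n,\vep)$-close to a given one form a dynamical ball. Let $N(n,\vep)$ be the least number of such balls needed to cover $X$. The topological entropy is the exponential growth rate of this number. When it vanishes, one turns to the polynomial entropy
$$\hp(f)=\lim_{\vep\to0}\limsup_{n\to\infty}\frac{\log N(n,\vep)}{\log n}\in[0,\infty],$$
see Marco \cite{Marco} and the survey \cite{KKW}. It is a conjugacy invariant, and $\hp(f^k)=\hp(f)$ for $k\neq0$. If some point is not recurrent, its first $n$ preimages are separated, so that $\hp(f)\ge1$ \cite{ACM}. For homeomorphisms the invariant is very flexible: Hauseux and Le Roux \cite{HL} realized every real value larger than $2$ on the sphere.\\

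\emph{The theorems of Yomdin and Gromov.}
For a $C^\infty$ map of a closed manifold, Yomdin \cite{Yom87} proved that the topological entropy is at least the exponential growth rate of the action on homology. For holomorphic maps of compact K\"ahler manifolds, Gromov \cite{Gro} proved the reverse inequality. It is natural to ask what remains of these theorems when exponential rates are replaced by polynomial degrees. The relations between the various slow growth invariants are discussed in \cite{CPR,FLS,KKW}.\\

\emph{Slow automorphisms of surfaces.}
Cantat and Paris-Romaskevich \cite{CPR} adapted Gromov's argument. They bounded $\hp(f)$ by the degree of growth of the volume of the graph of $(f,f^2,\dots,f^{n-1})$. For an automorphism of a compact K\"ahler surface with zero entropy this gives $\hp(f)\le4$, and
\begin{equation}\label{gromov}
\hp(f)\le2\quad\text{if $f$ acts trivially on cohomology.}
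\end{equation}
They raised the problem of finding all the values of $\hp$ on surfaces. They obtained a partial result (Theorem 5.1 of \cite{CPR}), and left open whether there is any finite value other than $0,1,2$ (see their introduction and their Question 5.1). We solve this problem. Of their results we only use (\ref{gromov}).\\

\emph{Complexity at small scales.}
The error term in Yomdin's theorem is the growth that takes place inside dynamical balls. Following \cite{Yom91}, Burguet, Liao and Yang \cite{BLY} estimated it as a function of the scale; see also \cite{BN}. They count charts on which all the iterates have bounded derivatives, keep every constant explicit, and then balance the scale against the number of iterates. They also show, by means of orbits which linger near a hyperbolic set, that analytic maps can carry complexity at all small scales.

Our upper bounds use a similar count, with affine charts adapted to an invariant fibration in place of semi-algebraic ones. Consider the map $(s,z)\mapsto(s,z+s^j)$, where $z$ lies on an elliptic curve. Blowing up $c\le j$ times makes the disc $|z|\le|s|^c$ macroscopic. On the annulus $|s|\asymp\delta$ the number of charts needed for $n$ iterates is then about
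$$m^2\min(m,\delta^{-2c}),\qquad m=n\delta^{j-c}.$$
The two terms balance at $\delta=n^{-1/(c+j)}$, where the count is $n^{6c/(c+j)}$. This beats the contribution $n^2$ of the unit scale as soon as $2c>j$.

For the lower bounds we distinguish orbits by their times of passage through a few regions, as in \cite{HL}. We control the returns of a rotation to a small disc by a lattice in $\RR^3$. This is a classical device, see for instance \cite{DMS}.

\section{Statements of results}

\subsection{The values of the polynomial entropy}

\begin{main}\label{values}
The set of polynomial entropies of automorphisms of compact K\"ahler surfaces is
$$\{0\}\cup\big(\QQ\cap[1,3]\big)\cup\{\infty\}.$$
Each of these values occurs on a projective surface.
\end{main}

Recall that an automorphism $f$ of a compact K\"ahler surface $X$ is of one of three types \cite{Giz,Can}. It may have positive entropy, and then $\hp(f)=\infty$. It may have an iterate in the identity component $\Aut^0(X)$. Otherwise its action on $H^2(X,\RR)$ grows quadratically, and $f$ is called \emph{parabolic}. A parabolic automorphism preserves a genus one fibration, and unless $X$ is a torus some iterate preserves every fiber (see \cite{CF} and \cite[Section 3]{CD}).

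\subsection{Parabolic automorphisms}
Near a singular fiber, after a ramified base change, an iterate of $f$ reads $(s,z)\mapsto(s,z+\tau(s))$, where $z$ is a flat coordinate on the smooth fibers. The \emph{order} $j$ of the fiber is the order of vanishing of $\tau$. Its \emph{depth} $c$ is the largest integer such that some curve of $X$ is a limit of flat discs with radius of the order of $|s|^c$. Precise definitions are given in Section \ref{models}, where we show that $0\le c\le j$.

\begin{main}\label{parabolic}
Let $f$ be a parabolic automorphism of a compact K\"ahler surface. Then
$$\hp(f)=\max\Big(2,\ \max\frac{6c}{c+j}\Big),$$
where the inner maximum is taken over the singular fibers of positive depth.
\end{main}

\begin{maincor}\label{examples}
Every rational number in $[2,3]$ is the polynomial entropy of a parabolic automorphism of a projective surface. If $E$ is an elliptic curve, the map $(s,z)\mapsto(s,z+s)$ has polynomial entropy $2$ on $E\times E$. It has polynomial entropy $3$ on the blow-up of the origin, and also on the Kummer K3 surface of $E\times E$.
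\end{maincor}

\subsection{Automorphisms in the identity component}

\begin{main}\label{connected}
Let $X$ be a compact K\"ahler surface and $f\in\Aut^0(X)$. Then $\hp(f)\in\{0\}\cup(\QQ\cap[1,2])$. All these values occur on rational surfaces.
\end{main}

So integrality fails even for flows, once non minimal surfaces are allowed. The simplest example has $\hp=4/3$ and lives on a Hirzebruch surface blown up four times.

\subsection{Failure of Yomdin's inequality at the polynomial scale}
Corollary \ref{examples} shows that the polynomial entropy of a parabolic automorphism can exceed the degree of growth in homology. In the real analytic category the opposite inequality fails too, by an arbitrarily large amount.

\begin{main}\label{yomdin}
For every $m\ge2$ there is a real analytic diffeomorphism $f$ of a closed manifold $M$ of dimension $3m$, and a constant $C$, such that
$$\hp(f)\le2\qquad\text{and}\qquad\|f^n_*|_{H_{m+1}(M,\RR)}\|\ge n^{m-1}/C\quad\text{for all }n\geq1.$$
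\end{main}

\begin{Que}
Does the polynomial entropy dominate the degree of growth in homology for volume preserving $C^\infty$ diffeomorphisms? Does it for automorphisms of compact K\"ahler manifolds of dimension at least three?
\end{Que}

\section{Local models and reparametrizations}\label{models}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for $A\lesssim B\lesssim A$. The constants may depend on $f$ and $\vep$, but not on $n$ or on the point considered. We treat two situations together.
\begin{itemize}
\item[(E)] $X$ has a genus one fibration over a curve $B$, and $f$ has infinite order and acts by a translation on each smooth fiber. We put $\tilde X=X$.
\item[(R)] $X$ is projective and $f$ is the time one map of a nontrivial algebraic action of $(\CC,+)$. By Rosenlicht's theorems \cite{Ros}, $X$ is birational to a product $B\times\PP^1$ on which the action is $z\mapsto z+t$. We let $\tilde X$ be a smooth surface dominating both birationally.
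\end{itemize}

\subsection{Semistable models}
Fix a point of $B$. By semistable reduction \cite[III.10]{BHPV}, there are a ramified cover of a neighborhood of this point by a disc $\Delta$, with coordinate $s$, and a smooth surface $Z$, proper over $\Delta$, with the following properties. Over $\Delta\setminus\{0\}$ it is the pull-back of $\tilde X$ and has smooth fibers. Its central fiber is reduced with normal crossings. The natural map $\psi:Z\to X$ is holomorphic. We shrink $\Delta$ whenever needed. By compactness, $X$ is covered by finitely many sets $\psi(Z)$.

Contracting $(-1)$-curves in the central fiber, we get a relatively minimal model $Y\to\Delta$. As the central fiber of $Z$ is reduced, $Z$ is obtained from $Y$ by successively blowing up \emph{smooth} points of the central fiber.

In case (E), the fiber $Y_0$ is of type $I_\mu$ for some $\mu\ge0$, and $Y$ has a section. We use Kodaira's normal form \cite[V.9--10]{BHPV}. The fiber over $s\ne0$ is $\CC/\Lambda$, with coordinate $z$ and $\Lambda=\ZZ+\omega(s)\ZZ$. If $\mu=0$, then $\omega$ is holomorphic on $\Delta$ with $\im\omega>0$. If $\mu\ge1$, then $\omega=\mu\ell$ with $\ell(s)=\frac{\log s}{2\pi i}$, and $Y$ is covered by the charts
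\begin{equation}\label{tate}
x_k=e^{2\pi i(z-k\ell)},\qquad y_k=s/x_k=e^{-2\pi i(z-(k+1)\ell)},\qquad |x_k|,|y_k|\le1,
\end{equation}
where $k\in\ZZ$ matters only modulo $\mu$. We always use branches of $\log s$ with bounded imaginary part.

The map $f$ induces an automorphism of $Y$, by uniqueness of the relatively minimal model. After passing to an iterate, it preserves each component of $Y_0$, and so it reads $z\mapsto z+\tau(s)$ with $\tau$ holomorphic on $\Delta$. If $\tau(0)$ is a torsion point of the central fiber, we iterate again and subtract a period to get $\tau(0)=0$. The \emph{order} $j$ is the order of vanishing of $\tau$ at $0$. It is finite because $f$ has infinite order, and $j=0$ means that $\tau(0)$ is not torsion.

In case (R), the central fiber of $Z$ is a tree of rational curves. If it is reducible, its ends are $(-1)$-curves. Hence we can contract it onto the component which meets the section $z=\infty$. Then $Y=\Delta\times\PP^1$, with fiber coordinate $(z-a_0(s))/s^{c_0}$ for some meromorphic $a_0$ and some $c_0\in\ZZ$, and the point $(0,\infty)$ is not blown up. Here we put $\tau=1$, $j=0$ and $\Lambda=\{0\}$.

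In both cases let $\Phi(s,z)\in X$ be the image under $\psi$ of the point $(s,z)$, for $s\ne0$ and $z\in\CC$. Then
$$f\circ\Phi(s,z)=\Phi(s,z+\tau(s)).$$
These points are dense in $\psi(Z)$, so it is enough to cover them by dynamical balls.

\subsection{Centers and depths}
Each exceptional curve of $Z\to Y$ appears as the curve $\{s=0\}$ in a chart $(s,u)$ given by
\begin{equation}\label{chart}
z=a(s)+s^{c_a}u,
\end{equation}
and $(1/u,su)$ is a chart at its point at infinity. In case (E), $c_a\ge1$ and $a$ is holomorphic, up to an integer multiple of $\ell$ when $\mu\ge1$. In case (R), $a$ is meromorphic and $c_a\in\ZZ$.

Call an exceptional curve \emph{terminal} if none of its points is blown up. If $\psi$ is constant on a terminal curve, it factors through the contraction of that curve. So we may and do assume that \emph{$\psi$ is nonconstant on every terminal curve}. In case (R), if $Z=Y$, we call $Y_0$ terminal. It is not contracted by $\psi$, because the nearby fibers are not.

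The \emph{centers} are the functions $a$ attached to the terminal curves, and $c_a$ is the \emph{depth} of $a$. In case (E) we add centers of depth $0$: the function $0$ if $\mu=0$, and the functions $k\ell$ if $\mu\ge1$. We also add all translates of centers by $\Lambda$, with the same depths. The resulting family $\cA$ consists of a finite number $Q$ of classes modulo $\Lambda$. The depth of the fiber is $c=\max_{a\in\cA}c_a$.

\begin{Lem}\label{metric}
We have, uniformly in $(s,z)$ and in $a,b\in\cA$,
\begin{align}
\|d\Phi\|&\lesssim\frac{|ds|}{|s|}+\sup_{b\in\cA}\frac{|dz-b'(s)ds|}{|s|^{c_b}+|z-b(s)|},\label{star}\\
|a'(s)-b'(s)|&\lesssim|a(s)-b(s)|/|s|.\label{motion}
\end{align}
\end{Lem}

\begin{proof}
Above a neighborhood of a blown up point of $Y$, the surface $Z$ is embedded in a product of $Y$ and of projective lines by finitely many functions $u=(z-b)/s^k$, with $b\in\cA$ and $k\le c_b$. For such a function,
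$$\frac{|du|}{1+|u|^2}\le\frac{2|dz-b'ds|}{|s|^k+|z-b|}+|k|\frac{|ds|}{|s|}.$$
As $\psi$ is Lipschitz, it remains to bound the metric of $Y$. In case (R), the fiber coordinate of $Y$ can be taken of the same form. If $\mu=0$, the metric is $\lesssim|ds|+|dz-\lambda'ds|$, where $\lambda$ is the period nearest to $z$. If $\mu\ge1$, then $|dx_k|=2\pi|x_k|\,|dz-k\ell'ds|$. In the chart (\ref{tate}) we have $|x_k|\lesssim(1+|z-b|)^{-1}$ for the nearest $b\in k\ell+\ZZ$, and similarly for $y_k$. This proves (\ref{star}).

Inequality (\ref{motion}) holds for any finite family of meromorphic germs, which settles case (R). In case (E), $a-b=e+p_1+p_2\omega$ if $\mu=0$, and $a-b=e+p_1+p_2\ell$ if $\mu\ge1$. Here $p_1,p_2\in\ZZ$ and $e$ belongs to a finite set of holomorphic germs. Apart from finitely many holomorphic germs, these functions have modulus $\gtrsim1+|p_2|$ and derivative $\lesssim(1+|p_2|)/|s|$.
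\end{proof}

\begin{Lem}\label{depth}
We have $c\le j$. In particular $Z=Y$ in case (E) when $j=0$.
\end{Lem}

\begin{proof}
Suppose that a terminal curve $D$ has a center $a$ with $c_a>j$. No nonzero multiple of $\tau$ is equal to a period up to $O(s^{j+1})$. So each of the $Q$ classes contains a center $b$ with $a+t\tau-b=O(s^{c_a})$ for at most one integer $t$. Choose $t$ different from these integers. Then the distance from $a+t\tau$ to the centers, divided by $|s|^{c_a}$, tends to infinity as $s\to0$. By (\ref{star}), the diameter of $\{\Phi(s,a+t\tau+s^{c_a}u):|u|\le1\}$ tends to zero. Hence $f^t\circ\psi$ is constant on $D$, which is impossible.
\end{proof}

The next lemma says that a passage near a terminal center can be seen in $X$. Let $d_0$ bound the cardinality of the fibers of $\psi$ on each terminal curve.

\begin{Lem}\label{visible}
For each $K\ge1$ there is $\vep_0>0$ with the following property. Let $a$ be the center of a terminal curve, $s\neq0$ be small, $|u|\le K$ and $K^{-1}\le|\gamma|\le K$. Then the points $\Phi(s,a+s^{c_a}(u+l\gamma))$, $0\le l\le d_0$, form a set of diameter at least $\vep_0$.
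\end{Lem}

\begin{proof}
In the chart (\ref{chart}) this diameter is continuous in $(s,u,\gamma)$. It is positive for $s=0$ by the choice of $d_0$. We conclude by compactness.
\end{proof}

\subsection{Reparametrizations at a given scale}
In this subsection we assume (R), or (E) with $j\ge1$. The very small scales contribute little.

\begin{Lem}\label{tiny}
The points $\Phi(s,z)$ with $|s|\le n^{-2}$ are covered by $O(n)$ dynamical balls.
\end{Lem}

\begin{proof}
Suppose that $z$ is at distance at least $n^{3/2}|s|^j$ from all centers of depth $j$. By (\ref{star}) and Lemma \ref{depth}, each of the first $n$ steps of the orbit has length $\lesssim|s|+n^{-3/2}$. These orbit segments have diameter $o(1)$, so they need $O(1)$ balls.

Otherwise the orbit segment lies in the chart (\ref{chart}) of a terminal curve of depth $j$. There it reads $u_t=u_0+t\gamma+O(1/n)$, with $\gamma=\lim\tau/s^j$ and $|u_t|\lesssim n^{3/2}$. Since $|s|(1+|u_t|)=o(1)$, the point $(s,u_t)$ is $o(1)$-close in $Z$ to $(0,u_0+t\gamma)$. Finally a translation of $\PP^1$ needs $O(n)$ dynamical balls.
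\end{proof}

The region $|s|\ge n^{-2}$ is covered by $O(\log n)$ discs $W=\{|s-s_0|<\delta/4\}$ with $\delta=|s_0|$. Fix one of them. Put $r_b=\delta^{c_b}$. Put $v=\delta^j$ in case (E) and $v=0$ in case (R), so that $|\tau'|\lesssim v/\delta$ on $W$.

\begin{Lem}[Reparametrization]\label{rep}
Let $s_1\in W$, $a\in\cA$ and $z_1=a(s_1)+w_1$. For $b\in\cA$ let
$$\rho_b=\min_{0\le t<n}\big(r_b+|z_1+t\tau(s_1)-b(s_1)|\big).$$
Let $\rho>0$ and $\kappa\ge1$ satisfy, for all $b\in\cA$,
\begin{equation}\label{hyp}
\rho\le\rho_b\qquad\text{and}\qquad|a(s_1)-b(s_1)|+nv\lesssim\kappa\rho_b.
\end{equation}
If $\eta$ is small, $s\in W$, $|s-s_1|\le\eta\delta/\kappa$ and $|w-w_1|\le\eta\rho$, then $\Phi(s,a(s)+w)$ is $(n,O(\eta))$-close to $\Phi(s_1,z_1)$.
\end{Lem}

\begin{proof}
Let $G=a(s)+w+t\tau(s)-b(s)$. By (\ref{motion}), $|a-b|$ varies by a bounded factor on $W$, and $|\partial_sG|\lesssim\kappa\rho_b/\delta$. Parametrize the segment from $(s_1,w_1)$ to $(s,w)$ by $[0,1]$. Along it $G$ has derivative $O(\eta\rho_b)$, so $r_b+|G|\ge\rho_b/2$. It remains to integrate (\ref{star}).
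\end{proof}

To count dynamical balls, we may therefore sort the points according to $a$ and to the dyadic sizes of $\rho$ and $\kappa$. We then count the cells of size $\delta/\kappa$ in $s$ and $\rho$ in $w$ that they occupy. Each cell needs $O(1)$ balls.

\section{The case of parabolic automorphisms}

We prove Theorem \ref{parabolic}. If $X$ is a torus, we replace $f$ by its linear part. This does not change the distances between orbits in a flat metric, and an iterate of the linear part is unipotent and preserves each fiber. So in all cases an iterate of $f$ satisfies (E). Throughout, $L=\log(1/\delta)$.

\subsection{Upper bound when $j\ge1$}
Fix a disc $W$ as above, so that $L\lesssim\log n$. Put $r=\delta^c$ and $m=nv/r$. We apply Lemma \ref{rep} in two ways. Note that
\begin{equation}\label{triangle}
|a(s_1)-b(s_1)|\lesssim\rho_b+|w_1|+nv.
\end{equation}

First choose $a$ so that $\rho:=\rho_a$ is minimal. Translating $z_1$ by a period, we may take $a$ among $Q$ fixed representatives. We have $r\le\rho\lesssim L$, which leaves $O(\log n)$ dyadic sizes. The point $w_1$ lies within $\rho$ of the segment $-[0,n]\tau(s_1)$. By (\ref{triangle}), condition (\ref{hyp}) holds with $\kappa=1+nv/\rho\le1+m$. There are $O(\kappa^2)$ cells in $s$. Over each of them the segment moves by $O(\rho)$, so $w_1$ occupies $O(\kappa)$ cells. In total we need $O((1+m)^3\log n)$ balls.

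Secondly take $a=0$ and $z_1$ in a fundamental domain, so that $|w_1|\lesssim L$. Then (\ref{hyp}) holds with $\rho=r$ and $\kappa=m+L/r$. We need $O(\kappa^2L^2r^{-2})$ balls.

Write $\delta=n^{-x}$, so that $m=n^{1-(j-c)x}$ and $r^{-2}=n^{2cx}$. If $x\ge1/(c+j)$, we use the first count. As $c\le j$, we have $m^3\le n^{6c/(c+j)}$. If $x\le1/(c+j)$, then $m\ge r^{-2}$, and the second count is
$$\lesssim L^4m^2r^{-2}=L^4\,n^{2+(4c-2j)x}.$$
The exponent is affine in $x$. It equals $2$ at $x=0$ and $6c/(c+j)$ at $x=1/(c+j)$. Summing over $W$ and using Lemma \ref{tiny}, we cover $\psi(Z)$ by
$$O\big(n^{\max(2,\,6c/(c+j))}\log^5n\big)$$
dynamical balls.

\subsection{Upper bound when $j=0$}
Here $Z=Y$. If $\mu=0$, the maps $f^t\circ\Phi$, $t<n$, have derivative $\lesssim|dz|+n|ds|$ for $z$ bounded. So $O(n^2)$ balls suffice.

Let $\mu\ge1$ and $|s|\asymp\delta$, and let $z$ lie in a fundamental domain, which is covered by $O(L)$ unit discs. For $t<n$, the point $z+t\tau$ lies in a chart (\ref{tate}) with $|k|\lesssim1+n/L$. As $\delta\lesssim1/L$, we get
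$$\|d(f^t\circ\Phi)\|\lesssim|dz|+n|ds|+(1+|k|)|ds|/\delta\lesssim|dz|+(1+n/L)|ds|/\delta.$$
Thus this annulus needs $O(L(1+n/L)^2)$ balls. For any constant $K$, the sum over the integers $L\le Kn$ is $O(n^2\log n)$. The remaining points are within $O(e^{-Kn/2})$ of $Y_0$. Since $f$ is Lipschitz on $Y$, for large $K$ they are $(n,\vep)$-close to points of $Y_0$. On each component of $Y_0$ the map is a M\"obius transformation, which needs $O(n)$ balls.

This completes the proof of the upper bound in Theorem \ref{parabolic}.

\subsection{The lower bound $2$}
We first check the known fact that $f$ has finite order on some smooth fiber (compare \cite{CD}). Suppose not. In a local model, fix $s_1\neq0$ and write $\tau(s_1)=\alpha_1+\alpha_2\omega(s_1)$ with $\alpha\in\RR^2$. An isolated zero of $\tau-\alpha_1-\alpha_2\omega$ would persist for nearby rational $\alpha$ and give such a fiber. So $\tau\equiv\alpha_1+\alpha_2\omega$ with $\alpha\notin\QQ^2$, and $\alpha_2=0$ if $\mu\ge1$. Then $j=0$, $Z=Y$, and $f$ acts on $Y$ as an element of a compact group. This holds in every local model, so the iterates of $f$ form a totally bounded set for the uniform distance on $X$. Two of them are then homotopic, and $f$ is not parabolic, a contradiction.

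Near such a fiber we have $\mu=0$ and $\tau(0)=0$, and we can take for $\psi$ an embedding. By Rouch\'e's theorem, for each small $\alpha\in\RR^2$ there is a small $s$ with $\tau(s)=\alpha_1+\alpha_2\omega(s)$. In the real trivialization given by the basis $(1,\omega)$, the map $f$ acts on this fiber as the rotation of $\RR^2/\ZZ^2$ by $\alpha$. Letting $\alpha$ run over a grid of mesh $1/n$, we get $N(n,\vep)\gtrsim n^2$ for small $\vep$.

\subsection{The lower bound at the critical scale}

\begin{Prop}\label{lower}
If a fiber has depth $c\ge1$ and order $j$, then $\hp(f)\ge6c/(c+j)$.
\end{Prop}

\begin{proof}
Let $a$ be a center of depth $c$. For small $\delta>0$ put
$$r=\delta^c,\qquad T=\lceil\delta^{c-j}\rceil,\qquad\theta=r/L^4,\qquad m=\lceil\theta^{-2}\rceil,\qquad n=\lceil L^3\rceil mT.$$
For $|s|\asymp\delta$, the map $f^T$ is a translation of length $|T\tau(s)|\asymp r$. For $\xi\in\RR^2$ we have $|\xi|\lesssim|\xi_1+\xi_2\omega(s)|\lesssim L|\xi|$. We denote by $\|\xi\|$ the distance from $\xi$ to $\ZZ^2$.\\

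\emph{First step: many rotation vectors.} For a small constant $\eta$, let
$$U=\{\alpha\in\RR^2:\ |\alpha_1+\alpha_2\omega(\delta)-T\tau(\delta)|\le\eta r\}.$$
This set has area $\gtrsim r^2/L$. On it $r/L\lesssim|\alpha|\lesssim r$ and $|\alpha_2|\lesssim r/\im\omega(\delta)$. On the circle $|s-\delta|=\delta/(10j)$ we have $|T\tau(s)-T\tau(\delta)|\gtrsim r$, whereas $\alpha_2(\omega(s)-\omega(\delta))=o(r)$, both for $\mu=0$ and for $\mu\geq1$. By Rouch\'e's theorem, each $\alpha\in U$ has a point $s_\alpha$ inside this circle with
$$T\tau(s_\alpha)=\alpha_1+\alpha_2\omega(s_\alpha).$$

\emph{Second step: most of them have regular returns.} The lattice
$$\Gamma_\alpha=\Big\{\Big(\frac km,\frac{k\alpha-p}\theta\Big):\ k\in\ZZ,\ p\in\ZZ^2\Big\}\subset\RR^3$$
has covolume $\asymp1$. Call $\alpha\in U$ good if $\Gamma_\alpha$ has no nonzero vector shorter than $1/L$. Such a short vector must have $0<|k|\le m/L$, and $p\neq0$ because $|\alpha|>\theta$. For given $k$ there are $O(k^2r^2)$ possible values of $p$. Each of them confines $\alpha$ to a disc of radius $\theta/(L|k|)$. So the bad set has area
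$$\lesssim\frac mL\cdot\frac{r^2\theta^2}{L^2}\asymp\frac{r^2}{L^3}.$$
The good set therefore has area $\gtrsim r^2/L$. It contains a $(\theta/m)$-separated set $S$ with at least $m^2$ elements. Consider the family of at least $m^3$ points
$$x(\alpha,k)=\Phi\big(s_\alpha,\,a(s_\alpha)-kT\tau(s_\alpha)\big),\qquad\alpha\in S,\quad0\le k<m.$$

\emph{Third step: close orbits share their returns.} Fix $(\alpha,k)$. By Minkowski's second theorem, $\Gamma_\alpha$ has a basis $e_1,e_2,e_3$ of vectors of length $O(L^2)$. It comes from a basis $(k_i,p_i)$ of $\ZZ^3$, and we may assume $k_i\ge0$. At each of the times
$$(k+lk_i)T,\qquad0\le l\le Q,\quad i=1,2,3,$$
the orbit of $x(\alpha,k)$ is within $O(L^3\theta)\le r$ of $a$ modulo $\Lambda$. By Lemma \ref{visible}, its next $d_0T$ steps form a set of diameter at least $\vep_0$, where $\vep_0$ does not depend on $\delta$. All these times are smaller than $n$.

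Let $x(\alpha',k')$ be $(n,\vep_0/4)$-close to $x(\alpha,k)$. During the same intervals of time, its orbit has diameter at least $\vep_0/2$ in $X$, while it travels a flat distance $O(r)$. By (\ref{star}), it is within $O(r)$ of some center at each time $(k+lk_i)T$. For each $i$, two of the $Q+1$ values of $l$ give centers of the same class. Hence
\begin{equation}\label{bohr}
\|k_i\,Q!\,\alpha'\|\lesssim r,\qquad i=1,2,3.
\end{equation}

\emph{Fourth step: the returns almost determine the orbit.} Let $\beta$ be one of the two coordinates of $Q!\,\alpha'$. By (\ref{bohr}) there are integers $q_i$ with $|k_i\beta-q_i|\lesssim r$. Since the $(k_i,p_i)$ form a basis of $\ZZ^3$, we can write $q_i=k_ih_0+p_i\cdot h$ with $h_0\in\ZZ$ and $h\in\ZZ^2$. The vector
$$V=\Big(\frac m\theta(\beta-h_0-h\cdot\alpha),\ h\Big)$$
satisfies $V\cdot e_i=(k_i\beta-q_i)/\theta=O(L^4)$. By Cramer's rule $|V|\lesssim L^8$. So $(h_0,h)$ takes $L^{O(1)}$ values, and $\beta=h_0+h\cdot\alpha+O(L^8\theta/m)$. As $S$ is $(\theta/m)$-separated, there are $L^{O(1)}$ possibilities for $\alpha'$.

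Now fix $\alpha'$. At time $kT$ the orbit of $x(\alpha',k')$ is within $O(r)$ of a center. If two values $k',k''$ give centers of the same class, then $\|(k'-k'')\alpha'\|\lesssim r$. So $k'-k''$ comes from a vector of $\Gamma_{\alpha'}$ of length $O(L^4)$. As $\alpha'$ is good, there are $L^{O(1)}$ such vectors, and thus $L^{O(1)}$ possibilities for $k'$.

We conclude that $N(n,\vep_0/8)\ge m^3L^{-O(1)}\ge\delta^{-6c}L^{-O(1)}$, while $n\le\delta^{-(c+j)}L^{O(1)}$. It remains to let $\delta$ tend to zero.
\end{proof}

The proof of Theorem \ref{parabolic} is complete.\\

\noindent{\it Proof of Corollary \ref{examples}.}\quad
Let $1\le c\le j$. Take a ramified cover $\tau:B\to E$ having a point $s=0$ where $\tau(s)=s^j$. For instance, extract a $j$-th root of a rational function on $E$ with a simple zero at the origin. The map $(s,z)\mapsto(s,z+\tau(s))$ of $B\times E$ acts on $H^1$ by a nontrivial unipotent matrix, so it is parabolic.

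Blow up $c$ times in succession the point over $s=0$ of the strict transform of $\{z=0\}$. In the coordinate $u=z/s^k$ the map reads $u\mapsto u+s^{j-k}$. So each point we blow up is fixed, and the map lifts to an automorphism. The only singular fiber has depth $c$ and order $j$. When $c/j$ runs over $\QQ\cap[1/2,1]$, the number $6c/(c+j)$ runs over $\QQ\cap[2,3]$.

On $E\times E$ there is no singular fiber. The blow-up of the origin is the case $c=j=1$. For the Kummer surface, a local model is $\Delta\times E$ blown up at the four $2$-torsion points of $\{0\}\times E$, with $\psi$ the quotient by $\pm1$. Again $c=j=1$.\hfill$\Box$

\section{The case of the identity component}

\subsection{Unipotent flows}
Assume (R). For a center $a$ put $\nu_a=-c_a$, which is nonnegative by Lemma \ref{depth}. For two distinct centers $a,b$ of the same local model, let $e_{ab}$ be the order of the pole of $a-b$ at $0$. We fix finitely many local models covering $X$.

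\begin{Prop}\label{unipotent}
In case (R) we have
$$\hp(f)=\max\Big(1,\ \max\Big(2-\frac{\nu_a+\nu_b}{e_{ab}}\Big)\Big),$$
where the inner maximum is taken over the pairs with $e_{ab}>\nu_a+\nu_b$.
\end{Prop}

\begin{proof}
\emph{Upper bound.} By Lemma \ref{tiny} it is enough to work over one disc $W$. Note that $r_b\ge1$ for all $b$. Given $(s_1,z_1)$, choose $a$ so that $\rho:=\rho_a$ is minimal. If $\rho\ge n^2$, the orbit segment has diameter $O(1/n)$ by (\ref{star}), and such points need $O(1)$ balls. So let $1\le\rho\le n^2$. Condition (\ref{hyp}) holds with
$$\kappa=\max\Big(1,\ \max_b\frac{|a(s_1)-b(s_1)|}{\rho_b}\Big).$$
The point $w_1$ lies within $\rho$ of $[-n,0]$, so it occupies $O(1+n/\rho)$ cells. Hence the points with $\kappa$ below a large constant need $O(n\log n)$ balls.

Otherwise let $b$ realize $\kappa$. The horizontal segment $z_1+[0,n]$ passes within $\rho_b$ of both $a(s_1)$ and $b(s_1)$. Therefore, at $s_1$,
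$$|\im(a-b)|\le2|a-b|/\kappa\qquad\text{and}\qquad\kappa\le|a-b|\le2n.$$
As $\kappa$ is large, $a-b$ has a pole, of order $e=e_{ab}$, and $\delta^{-e}\lesssim n$. Since $\log(a-b)+e\log s$ is holomorphic at $0$, the first inequality puts $s_1$ within $O(\delta/\kappa)$ of boundedly many arcs of length $O(\delta)$. So $s_1$ occupies only $O(\kappa)$ cells. The total number of cells is
$$\lesssim\frac{\kappa n}\rho\lesssim\frac{n\,\delta^{-e}}{r_ar_b}=n\,\delta^{\nu_a+\nu_b-e}.$$
This is $O(n)$ if $e\le\nu_a+\nu_b$, and $O(n^{2-(\nu_a+\nu_b)/e})$ otherwise. Summing over $W$ and over the dyadic sizes of $\rho$ and $\kappa$ costs a factor $O(\log^3n)$.

\emph{Lower bound.} A general point is not recurrent, so $\hp(f)\ge1$. Let $e=e_{ab}>\nu_a+\nu_b$, $T_a=\lceil n^{\nu_a/e}\rceil$ and $T_b=\lceil n^{\nu_b/e}\rceil$. Take
$$t_1\in[0,n/4]\cap d_0T_a\ZZ,\qquad t_2\in[n/2,3n/4]\cap d_0T_b\ZZ.$$
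For large $n$, the equation $b(s)-a(s)=t_2-t_1$ has a solution with $|s|\asymp n^{-1/e}$. The orbit of $x(t_1,t_2)=\Phi(s,a(s)-t_1)$ is at $a$ at time $t_1$, and at $b$ at time $t_2$. By Lemma \ref{visible}, it has diameter at least $\vep_0$ during each of the intervals $[t_1,t_1+d_0T_a]$ and $[t_2,t_2+d_0T_b]$.

On the other hand, by (\ref{star}), the first $n$ steps of this orbit have total length
$$\lesssim\sum_{b'\in\cA}\sum_{t<n}\frac1{1+|a(s)-t_1+t-b'(s)|}\lesssim\log n,$$
where $b'$ now runs over the centers. So there are only $O(\log n)$ non overlapping intervals of time during which it has diameter at least $\vep_0/2$. Hence $x(t_1,t_2)$ is $(n,\vep_0/4)$-close to at most $O(\log^2n)$ members of the family. This gives $N(n,\vep_0/8)\gtrsim n^2/(T_aT_b\log^2n)$.
\end{proof}

\subsection{Proof of Theorem \ref{connected}}
\emph{Examples.} Let $1\le c\le j$. Consider the Hirzebruch surface compactifying the line bundle $\mathcal O(j)$ over $\PP^1$, with affine coordinates $(s,\zeta)$. Let $\CC$ act by $\zeta\mapsto\zeta+ts^j$. Over $s=0$, blow up $c$ times along $\{\zeta=0\}$ and $c$ times along $\{\zeta=1\}$. The action lifts, as in the proof of Corollary \ref{examples}.

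In the coordinate $z=\zeta/s^j$ the two centers are $0$ and $s^{-j}$. Both have $\nu=j-c$, and $e=j$. Every other fiber has a single center. By Proposition \ref{unipotent},
$$\hp(f)=\max(1,2c/j).$$
This gives all rational numbers in $[1,2]$. The identity gives $0$.\\

\emph{Reduction of the general case.} By Fujiki and Lieberman \cite{Fuj,Lie}, $\Aut^0(X)$ is an extension of a compact torus by a linear algebraic group acting meromorphically. If it is compact, $f$ is an isometry for some metric and $\hp(f)=0$. Otherwise $X$ is covered by rational curves, hence projective, and $\Aut^0(X)$ is an algebraic group.

Passing to an iterate, we assume that the Zariski closure $G$ of $f^\ZZ$ is connected. It is an extension of an abelian variety by a group $(\CC^*)^p\times\CC^q$, and its maximal compact subgroup maps onto the abelian variety. So $f=khu$ with commuting factors, where $k$ lies in a compact group, $h\in(\RR_{>0})^p$ and $u\in\CC^q$. Using a $k$-invariant metric, we see that $\hp(f)=\hp(hu)$. So let $f=hu$. If $h$ is trivial, then either $f$ is the identity or Proposition \ref{unipotent} applies.\\

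\emph{The case where $h$ is not trivial.} We show that $\hp(f)\in\{1,2\}$. By (\ref{gromov}), $\hp(f)\le2$. The map $h$ is the time one map of the gradient flow of a Morse--Bott function, whose critical manifolds and their stable and unstable bundles are complex \cite{Fra}. There are one minimal component $F_-$ and one maximal component $F_+$. As $X$ is a surface, the other components are isolated saddles. The map $u$ preserves each component. Since $u$ lies in an algebraic action of $\CC$, the norm $\|Du^t\|$ grows at most polynomially.

A saddle of $h$ is thus a hyperbolic saddle of $f$. If there is one, then for all $t_1\le n/3$ and $2n/3\le t_2<n$ some orbit enters a fixed linearizing neighborhood at time $t_1$ and leaves it at time $t_2$. A dynamical ball determines $(t_1,t_2)$ up to a bounded error. So $\hp(f)=2$.

Suppose that there is no saddle. On compact subsets of $X\setminus F_\mp$, the maps $f^t=u^th^t$ approach $F_\pm$ uniformly and exponentially fast as $t\to\pm\infty$. In particular $\hp(f)\ge1$. If $u$ fixes $F_-$ and $F_+$ pointwise, then $d(x,fx)\lesssim d(x,F_-\cup F_+)$. So each orbit stays $\vep$-close to one point before, and to one point after, an interval of time of bounded length. Hence $N(n,\vep)=O(n)$ and $\hp(f)=1$.

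Otherwise, up to inverting $f$, we have $F_+\simeq\PP^1$ and $f$ acts on it by a nontrivial translation. The retraction $R=\lim_{t\to+\infty}h^t:X\setminus F_-\to F_+$ is continuous and commutes with $f$. It maps a regular level $\Sigma$ of the Morse--Bott function onto $F_+$. Fix a point $y\in F_+$ which is not fixed by $f$. For all $t_1,t_2$ as above, there is a point $x$ with $f^{t_1}x\in\Sigma$ and $R(f^{t_2}x)=y$. Again a dynamical ball determines $(t_1,t_2)$ up to a bounded error, and $\hp(f)=2$.\hfill$\Box$\\

\noindent{\it Proof of Theorem \ref{values}.}\quad
By Theorem \ref{parabolic} and Lemma \ref{depth}, a parabolic automorphism has polynomial entropy in $\QQ\cap[2,3]$. All these values occur by Corollary \ref{examples}. The other automorphisms of zero entropy are covered by Theorem \ref{connected}. The value $\infty$ is taken by a linear Anosov automorphism of $E\times E$.\hfill$\Box$

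\section{Analytic examples with fast growth in homology}

We prove Theorem \ref{yomdin}. We twist along the orbits of a torus action, which produces growth in homology. At the same time we push all points towards the fixed points of the action. The twisting then takes place at small scales, except during a bounded number of steps.

\subsection{The manifold}
Let $\TT^m=(S^1)^m$ act on $\CC^m$ coordinatewise, and consider the invariant homogeneous polynomial
$$g(z)=2m^m|z_1|^2\cdots|z_m|^2-|z|^{2m}.$$
Its only critical values on the unit sphere are $\pm1$. It equals $1$ at $\theta_0=(1,\dots,1)/\sqrt m$, and $-1$ at the points of the sphere where a coordinate vanishes. Let
$$P=\{(z,h,y)\in\CC^m\times\RR^2:\ |z|^2+h^2+y^2=1,\ g(z)=yh\}.$$
The torus acts on $P$ with four fixed points, $(0,0,\pm1)$ and $(0,\pm1,0)$.

\begin{Lem}
The set $P$ is a closed orientable analytic manifold of dimension $2m$, and every critical point of the function $y$ on $P$ is one of the four fixed points. Moreover $(y,\theta)$, with $\theta=z/|z|\in S^{2m-1}$, are global coordinates on $\{0<|y|<1\}$.
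\end{Lem}

\begin{proof}
At the four fixed points, $d(yh)$ does not vanish on the ambient sphere, so $P$ is a regular level there. Where $y=0$ and $z\ne0$, we have $g(z)=0$, and $g$ has a nonzero derivative in $\theta$. Where $0<|y|<1$, we have $z\neq0$, and the second equation reads
\begin{equation}\label{meridian}
h/|z|^{2m}=g(\theta)/y.
\end{equation}
For fixed $(y,\theta)$, the left side is a diffeomorphism from the half circle $|z|^2+h^2=1-y^2$, $|z|>0$, onto $\RR$. So away from the fixed points the equation is regular on each level of $y$ in the sphere. All the assertions follow.
\end{proof}

Let $\varphi$ be the time one map of the gradient flow of $y$ on $P$. It is analytic and commutes with $\TT^m$. We put
$$M=\TT^m\times P,\qquad f(\alpha,x)=(\alpha,\alpha\cdot\varphi(x)).$$

\subsection{Polynomial entropy}
Let $U$ be the union of the balls of radius $\vep$ around the four fixed points, with $\vep$ so small that no step goes from one of these balls to another. Outside $U$, each step increases $y$ by at least some $\kappa>0$. Choose $0<\eta<\kappa/2$ so small that $\{|y|\ge1-\eta\}\subset U$.

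For an orbit segment of length $n$, let $t_1$ be the first time with $y>-1+\eta$, and $t_2$ the first time with $y\ge\eta$. Put $t_i=n$ if there is no such time. The two bands $\eta\le|y|\le1-\eta$ contain no critical point, so they are crossed in bounded time. While $|y|<\eta$, the orbit lies in $U$ except possibly at the last step.

Thus, apart from the times within a bounded distance of $t_1$ or $t_2$, the second coordinate stays in a single ball during each of the three remaining intervals of time. The orbit segment is determined up to $2\vep$ by $t_1$, $t_2$, these three balls, the value of $\alpha$ up to $\vep$, and the positions up to $\vep$ at the boundedly many exceptional times. Hence $N(n,2\vep)=O(n^2)$.

\subsection{Growth in homology}
Let $S$ be the closure of $\{0<y<1,\ \theta\in\TT^m\theta_0\}$. By (\ref{meridian}), $h\ge0$ on $S$, and $S$ is the suspension of $\TT^m$ with vertices $(0,1,0)$ and $(0,0,1)$. It carries a class $[S]\in H_{m+1}(P,\RR)$.

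Let $\sigma$ be the simplex of the points of $S^{2m-1}$ with real nonnegative coordinates. Let $S'$ be the closure of
$$\{y=1/2,\ \theta\in\sigma\}\cup\{0<y\le1/2,\ \theta\in\partial\sigma\}.$$
On the second piece $g(\theta)=-1$. So $h<0$ there, and this piece closes up as a cone with vertex $(0,-1,0)$. Hence $S'$ is a topological sphere of dimension $m-1$. It meets $S$ only at $(y,\theta)=(1/2,\theta_0)$, where both are smooth and transverse. Therefore $[S]\ne0$.

Let $S_1\subset S$ be the suspension of the orbit of $\theta_0$ under the first circle factor. It is a $2$-sphere. Let $C=\{\alpha_1=1\}\times S_1\subset M$, a cycle of dimension $m+1$. The map $f^n$ is homotopic to $(\alpha,x)\mapsto(\alpha,\alpha^n\cdot x)$, and $(\alpha,x)\mapsto\alpha^n\cdot x$ sends $C$ onto $S$ with degree $\pm n^{m-1}$. So the projection of $f^n_*[C]$ to $H_{m+1}(P,\RR)$ is $\pm n^{m-1}[S]$. This proves Theorem \ref{yomdin}.\hfill$\Box$

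\end{document}
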